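\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Def}{\mathfrak D}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\DA}{\mathsf{Def}_A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\px}{\mathsf x}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[How singular is the deformation space?]{How singular is the deformation space of complete affine structures on the $n$-torus?}
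\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The deformation space of complete affine structures on the $n$-torus is a topological manifold only when $n\le 2$. As $n$ varies, these spaces exhibit, up to a Euclidean factor, every singularity of every real algebraic set defined over $\Z$. The same construction proves Vakil's Murphy's law, without retraction, for the Hilbert scheme of points of affine $12$-space.
\end{abstract}

\maketitle

\section{Introduction}

In every dimension, marked complex tori are classified by their period matrices, and these form a smooth manifold. Baues and Goldman \cite{BG} found a similar picture for complete affine structures on the $2$-torus. The periods of a canonical parallel $1$-form give a homeomorphism of the deformation space $\Def_c(T^2)$ with $\R^2$, on which the mapping class group acts linearly. They asked in what sense this space is smooth, and observed that the periods need not vary differentiably in a differentiable family through the Euclidean structure.

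We take up their question for the $n$-torus. Periods of polynomial $1$-forms provide coordinates for all $n$, and these do vary differentiably in families. They identify $\Def_c(T^n)$ with the real algebraic cone $\cN_n$ of commutative, associative, nilpotent products on $\R^n$. This description is known. Our purpose is to find out what kind of space it describes.

We first show that \emph{$\Def_c(T^n)$ is a topological manifold if and only if $n\le2$} (Theorem~\ref{thm:manifold}). The main result, Theorem~\ref{thm:main}, says that no weaker form of local regularity survives in high dimensions:
\begin{quote}
\emph{Let $\px$ be any point of the real zero set $\cX(\R)$ of any system of polynomials with integer coefficients. For infinitely many $n$ there is a complete affine $n$-torus at which the germ of $\Def_c(T^n)$ is analytically isomorphic to the germ of $\cX(\R)\times\R^l$ at $(\px,0)$, for some $l$.}
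\end{quote}
Since $\cN_n$ is itself defined over $\Z$, no larger class of singularities could occur. The tori can be chosen with exactly twelve independent parallel $1$-forms.

The proof settles a problem in algebraic geometry as well. In the terminology of Vakil \cite{Vakil}, a moduli space satisfies \emph{Murphy's law} if every singularity of finite type over $\Z$ appears on it, up to smooth morphisms. The Hilbert scheme of points is missing from Vakil's list of such spaces. Erman \cite{Erman} proved the law for its Hilbert function strata. Jelisiejew \cite{Jel} proved it \emph{up to retraction} for the Hilbert scheme of points of $\A^{16}$: every singularity type is a retract of one that appears there. We obtain the law itself, for $\A^{12}$ (Theorem~\ref{thm:hilb}).

\medskip
Complete affine structures on $T^2$ were classified by Kuiper \cite{Kuiper}. Baues \cite{BauesV}, \cite[Corollary 2.7]{BauesD} showed that $\Def_c(T^n)$ is homeomorphic to a real algebraic set, and the link with nilpotent algebras is pointed out in \cite{BG}. Goldman \cite{Goldman} identified $\Def_c(T^2)$ with the cone on a twisted cubic. Recently Li, Liu and Xu \cite{LLX} described the deformations of compact Euclidean affine manifolds by the associativity equations. They computed local equations for the complete structures on $T^3$, from which the case $n=3$ of Theorem~\ref{thm:manifold} can be read off.

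Universality theorems go back to Mn\"ev \cite{Mnev}. Scheme-theoretic versions are due to Lafforgue \cite{Laf} and Lee--Vakil \cite{LV}, and a version for representation varieties to Kapovich--Millson \cite{KM}. Lemma~\ref{lem:mnev} below is a variant of Mn\"ev's theorem. Our algebras are quotients of a threefold tensor power of an algebra $G$ studied by Satriano and Staal \cite{SS}, who showed that $G$ and certain of its socle quotients are smooth points of the Hilbert scheme. The device of controlling deformations by a bilinear quadric comes from \cite{Jel}.

The new step is to record a configuration of points and lines in the socles of the three factors. Flatness in the top degree then expresses the incidences of the configuration, and all remaining deformations are unobstructed. This last property is what removes the retraction.

\section{Generalities on affine tori}

Let $\Aff(n)$ be the affine group of $\R^n$. A \emph{marked complete affine $n$-torus} is a homomorphism $h:\Z^n\to\Aff(n)$ defining a proper action with compact quotient $M$. The \emph{deformation space} $\Def_c(T^n)$ is the space of conjugacy classes of such $h$, with the quotient topology. Thus markings are taken up to homotopy, as in \cite{BauesD}. For $n=2$ this is the space of \cite{BG}.

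\subsection*{Nilpotent algebras}
Let $\cN_n$ be the scheme of commutative associative products $\mu$ on $n$-space whose multiplication operators $L_v$ all have trace zero. For a real point, $L_v^j=L_{v^j}$ has trace zero for all $j\ge1$, so $L_v$ is nilpotent. Hence $\cN_n(\R)$ is the set of commutative associative nilpotent products on $\R^n$. We recall the following known fact, with its short proof.

\begin{proposition}\label{prop:period}
There is a $\GL(n,\Z)$-equivariant homeomorphism $\Def_c(T^n)\to\cN_n(\R)$. A differentiable family of holonomy homomorphisms gives a differentiable map to $\cN_n(\R)$, and every such map arises in this way.
\end{proposition}

\begin{proof}
By \cite{FGH} and \cite[\S1]{FG}, $h$ is unipotent and extends to a simply transitive unipotent action of $\R^n$. Let $\xi_v$, for $v\in\R^n$, be the commuting affine vector fields generating this action. They depend polynomially on $h$. After a conjugation, $\xi_v(p)=v+L_vp$ with $L_v$ nilpotent. The fields commute exactly when $L_vw=L_wv$ and $L_vL_w=L_wL_v$. So $\mu(v,w)=L_vw$ lies in $\cN_n(\R)$, and
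\begin{equation}\label{eq:mu}
\nabla_{\xi_v}\xi_w=\xi_{\mu(v,w)}.
\end{equation}
This formula shows that $\mu$ is a conjugation invariant, equivariant, rational function of $h$ without poles.

Conversely, let $N=(\R^n,\mu)$ be a nilpotent algebra. Let $m\in\Z^n$ act on the affine space $1+N$ as multiplication by $\exp(m)$. The diffeomorphism $\exp:N\to1+N$ conjugates integer translations to this action $h_\mu$, which is therefore proper and cocompact. It depends polynomially on $\mu$. Its vector fields are $v+L_vp$, so the two constructions are inverse to each other.
\end{proof}

\subsection*{Periods}
Let $\alpha_i$ be the standard basis of $\Z^n$, and let $\theta^k$ be the coframe on $M$ dual to $\xi_i=\xi_{\alpha_i}$. By \eqref{eq:mu}, the structure constants are periods:
\[
\mu_{ij}^k=-\int_{\alpha_j}\nabla_{\xi_i}\theta^k .
\]
A parallel $1$-form on $M$ is invariant under the Zariski closure of $h(\Z^n)$, so it is a linear combination of the $\theta^k$. Hence the parallel $1$-forms make up the dual space of $N/N^2$.

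\subsection*{Example}
The $2$-torus with period class $\mathsf k=(k_1,k_2)$ in \cite{BG} has
\[
\mu(v,w)=(\mathsf k\cdot v)(\mathsf k\cdot w)\,(k_2,-k_1).
\]
This is the cubic parametrization of the cone in \cite{Goldman}.

\subsection*{Deformation functors}
From now on $k$ is either $\R$ or a finite field, and $\mathfrak o$ is $\R$ or the ring of Witt vectors of $k$, respectively. Finite fields are needed only for Theorem~\ref{thm:hilb}. We write $C$ for an Artin local $\mathfrak o$-algebra with residue field $k$ and maximal ideal $\mm$. We write $C'\to C$ for a \emph{small extension}, that is, a surjection whose kernel is generated by some $\epsilon\ne0$ with $\epsilon\mm'=0$. For a $k$-vector space $V$ with a basis, $V_C$ is the free $C$-module on that basis.

A morphism $\mathcal E_1\to\mathcal E_2$ of functors of such rings is \emph{smooth} if
\[
\mathcal E_1(C')\longrightarrow\mathcal E_1(C)\times_{\mathcal E_2(C)}\mathcal E_2(C')
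\]
is onto for all small extensions. Call two functors \emph{equivalent} if they are joined by a chain of smooth morphisms in either direction. All our functors have hulls \cite{Schl}. A smooth morphism makes the hull of its source a power series ring over the hull of its target. Thus the hulls of equivalent functors become isomorphic after adjoining power series variables to each.

For a scheme $\cX$ with a chosen $k$-point, $\widehat\cX$ is the functor of lifts of that point. For a finite dimensional commutative unital $k$-algebra $A$, we let $\DA(C)$ be the set of isomorphism classes of flat deformations of $A$ over $C$.

\section{Configurations of points and lines}

A \emph{configuration} in a $k$-vector space $Y$ is a finite set of one-dimensional subspaces (\emph{points}) and two-dimensional subspaces (\emph{lines}) such that:
\begin{itemize}
\item each line contains at least three of the points;
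\item two distinct lines meet either in zero or in one of the points.
\end{itemize}
Let $\cI(C)$ be the set of ways to lift all members to direct summands of $Y_C$, preserving all inclusions.

\begin{lemma}\label{lem:mnev}
Let $\cX$ be an affine scheme of finite type over $\Z$, and $\px\in\cX(k)$. If $k$ is finite, enlarge it suitably. Then there is a configuration in a vector space $Y_0$ such that, for every finite dimensional $Y\supset Y_0$, the functor $\cI$ is equivalent to $\widehat\cX$.
\end{lemma}

\begin{proof}
\step{The equations:}
Let $\cX$ be defined by polynomials $f$ in $N$ variables $\xi_i$. Introduce variables $\eta_i,\eta_i',g$, and substitute $\xi_i=\eta_i'-\eta_i$. Write each $f$ as $f^+-f^-$, where $f^\pm$ are nonempty sums of monomials in $\eta,\eta'$, with repetitions allowed.

We compute $g-f^\pm$ from the inputs $\eta_i,\eta'_i,g$ by the operations
\[
\rho\mapsto1/\rho,\qquad \rho\mapsto1-\rho,\qquad(\rho,\rho')\mapsto\rho\rho'.
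\]
Start with $h=g$. To subtract a monomial $m$ from $h$, form $1/h$, multiply by the factors of $m$ one at a time, form $1-m/h$, and multiply by $h$. Assign a new variable to the result of each operation, and add the equations $g-f^+=g-f^-$.

Let $\cX'$ be the scheme of solutions in which no variable takes the value $0$ or $1$. It is open in $\cX\times\A^{N+1}$. On the fibre over $\px$ every variable is a nonconstant rational function: this is clear for the inputs, and the others depend on $g$. So $\cX'$ has a $k$-point over $\px$ if $k$ is infinite or large enough. We replace $\cX$ by $\cX'$ and $\px$ by this point, and give the variables their values there.

\step{The configuration:}
For each variable $\rho$ take a copy of $k^2$, called a \emph{block}, with the points $\infty,0,1,\rho$ of its projective line. For each product $\rho''=\rho\rho'$ take a further block with the five distinct points $\infty,0,1,\rho,\rho''$. Let $Y_0$ be the direct sum of the blocks. Normalize the cross-ratio by $[\infty,0,1,\rho]=\rho$. Then
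\[
[\infty,0,\rho,1]=1/\rho,\qquad[\infty,1,0,\rho]=1-\rho,\qquad[\infty,0,\rho,\rho'']=\rho''/\rho .
\]
So our equations amount to a list of \emph{comparisons}, each saying that a quadruple $(q_i)$ in a block $L$ has the same cross-ratio as a quadruple $(q_i')$ in another block $L'$. The block of a product is compared with those of $\rho$, $\rho'$ and $\rho''$. No two blocks are compared twice.

For each comparison choose an isomorphism $L\to L'$ carrying $q_i$ to $q_i'$. To the blocks and their points add its graph $L''$, the four lines $M_i=q_i+q_i'$, and the four points $L''\cap M_i$. The lines $L,L',L''$ and the lines $M_i$ belong to the two rulings of a smooth quadric in $\mathbb P(L\oplus L')$, and they meet only in the twelve listed points. The spaces $L\oplus L'$ of different comparisons share at most a block, and an added line meets a block in zero or in a listed point. We therefore have a configuration, with only the evident inclusions.

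\step{Its deformations:}
Lift the blocks and their points arbitrarily. The blocks remain independent, and the lifts of the $M_i$ are determined. A lift of $L''$ is spanned by two of its points, so it lies in the sum of the two lifted blocks. It must be the graph of an isomorphism matching the lifted quadruples, and it determines the lifts of its four points. Such an isomorphism exists exactly when the cross-ratios agree, and is then unique up to a unit. Hence cross-ratios define a smooth morphism $\cI\to\widehat\cX$.
\end{proof}

\subsection*{Tensors}
Take a configuration in a space $U_2$. List its points as $p_i$, and list all its members, points included, as $W_j$. Let $U_1,U_3$ be spaces with bases $b_i,c_j$, which may be longer than these lists. Put $p_i=0$ and $W_j=0$ for the extra indices. Define
\begin{equation}\label{eq:R}
R_{12}=\bigoplus_i b_i\otimes p_i\subset U_1\otimes U_2,\qquad
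R_{23}=\bigoplus_j W_j\otimes c_j\subset U_2\otimes U_3 ,
\end{equation}
and $K=R_{12}\otimes U_3+U_1\otimes R_{23}$. Then
\begin{equation}\label{eq:K}
(U_1\otimes U_2\otimes U_3)/K=\bigoplus_{i,j}b_i\otimes U_2/(p_i+W_j)\otimes c_j .
\end{equation}
Let $\cR(C)$ be the set of lifts of $R_{12},R_{23}$ to direct summands for which the corresponding quotient $(U_1\otimes U_2\otimes U_3)_C/\tilde K$ is free.

\begin{lemma}\label{lem:tensor}
The functors $\cR$ and $\cI$ are equivalent.
\end{lemma}

\begin{proof}
Let $\cI^+$ classify an element of $\cI$ together with lifts of the two bases. It is smooth over $\cI$. Either $p_i\subset W_j$ or $p_i\cap W_j=0$, so \eqref{eq:R} defines a morphism $\cI^+\to\cR$, by \eqref{eq:K}. We show that it is smooth.

Take an element of $\cR(C')$ whose reduction comes from $\cI^+(C)$. Lift the bases and the members of the configuration to $C'$, disregarding the inclusions. The two given summands are then spanned by elements
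\begin{align*}
\tilde b_i\otimes\tilde y&+\epsilon\sum_l b_l\otimes\alpha_{li}(y)&&(\tilde y\in\tilde p_i),\\
\tilde y\otimes\tilde c_j&+\epsilon\sum_l\beta_{lj}(y)\otimes c_l&&(\tilde y\in\tilde W_j).
\end{align*}
Here $y$ is the reduction of $\tilde y$, and $\alpha_{li}:p_i\to U_2/p_l$ and $\beta_{lj}:W_j\to U_2/W_l$ are linear maps. By changing $\tilde p_i$ and $\tilde W_j$ we arrange $\alpha_{ii}=0$ and $\beta_{jj}=0$.

Suppose $0\ne p_i\subset W_j$, and let $\tilde y$ generate $\tilde p_i$. Then $\tilde y-\epsilon\gamma\in\tilde W_j$ for some $\gamma\in U_2$. Multiply the corresponding spanning elements by $\tilde c_j$ and $\tilde b_i$ respectively, and subtract. The result lies in $\tilde K$ and is divisible by $\epsilon$. Since the quotient by $\tilde K$ is free, it follows that
\[
b_i\otimes\gamma\otimes c_j+\sum_l b_l\otimes\alpha_{li}(y)\otimes c_j-\sum_l b_i\otimes\beta_{lj}(y)\otimes c_l\in K .
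\]
By \eqref{eq:K}, this means
\[
\gamma\in W_j,\qquad\alpha_{li}(y)\in p_l+W_j,\qquad\beta_{lj}(y)\in p_i+W_l .
\]

The first condition says that the inclusions persist over $C'$. The second, for $W_j=p_i$, says that $\alpha_{li}$ is a multiple of the natural map $p_i\to U_2/p_l$. The third says that $\beta_{lj}$ sends each point in $W_j$ into the image of that point in $U_2/W_l$. For $l\ne j$, the intersection $W_j\cap W_l$ is zero or a point of the configuration, so $\beta_{lj}$ kills it and induces an endomorphism of $W_j/(W_j\cap W_l)$. This space either has dimension at most one, or has dimension two and contains three distinct eigenlines. So $\beta_{lj}$ is also a multiple of the natural map. All these multiples are absorbed by changing $\tilde b_i$ and $\tilde c_j$.
\end{proof}

\section{Algebras with twelve generators}

\subsection*{One factor}
Fix $a\ge2$. Let $V_i$ and $D_i$ be the spaces of forms of degree $i$ in $s,t$ and in $u,v$, respectively. Put
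\[
\Lambda=\bigoplus_iV_i\otimes D_i=k[x_1,x_2,y_1,y_2]/(\omega),\qquad\omega=x_1y_2-x_2y_1,
\]
where $x_1=su$, $x_2=tu$, $y_1=sv$, $y_2=tv$. Let $G$ be the quotient of $\Lambda$ by the elements
\[
f_{w,m}=w^{a+1}m\qquad(w\in\{u,v\},\ m\in V_{a+1}\text{ a monomial}).
\]
Then $G_i=V_i\otimes E_i$, where $E=k[u,v]/(u^{a+1},v^{a+1})$. The top degree of $G$ is $2a$. We regard $U=V_{2a}\,u^av^a$ both as $G_{2a}$ and as a subspace of $\Lambda$. Let $U^\ev\subset U$ be spanned by the monomials with even exponent of $s$. It has dimension $a+1$.

The generators satisfy the \emph{linear syzygies}
\begin{equation}\label{eq:lin}
(sw')f_{w,tm}-(tw')f_{w,sm}=0\qquad(w,w'\in\{u,v\},\ m\in V_a\text{ a monomial}).
\end{equation}
Correspondingly, define $\partial:\Hom(V_{a+1},G_i)\to\Hom(V_a,G_{i+1})^{\oplus2}$ by
\[
(\partial\psi)_{w'}(m)=sw'\,\psi(tm)-tw'\,\psi(sm).
\]

\begin{lemma}\label{lem:G}
\begin{itemize}
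\item[(a)] In degrees at most $2a$, the syzygies of the $f_{w,m}$ over $\Lambda$ are generated by \eqref{eq:lin}.
\item[(b)] For $i<2a$, the kernel of $\partial$ consists of the multiplications by elements of $V_{i-a-1}\otimes E_i$. In particular it is zero for $i\le a$.
\item[(c)] For $i=2a-1$, the map $\partial$ is surjective.
\item[(d)] An element of $G_i$, $i<2a$, whose products with $x_1,x_2,y_1,y_2$ all lie in $U^\ev$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The ideals generated by the $f_{u,m}$ and by the $f_{v,m}$ meet only in degrees at least $2a+2$. For fixed $w$, the syzygies of degree $a+1+i$ form the space $D_i\otimes\ker(V_i\otimes V_{a+1}\to V_{a+1+i})$. The kernel here is spanned by the $V_{i-1}$-multiples of the elements $s\otimes tm-t\otimes sm$.

(b) No nonzero element of $E_i$ is killed by both $u$ and $v$. So $\partial\psi=0$ means $s\psi(tm)=t\psi(sm)$. The quotient $\psi(m)/m$ is then the same for all monomials $m\in V_{a+1}$. It has no denominator, because $s^{a+1}$ and $t^{a+1}$ are coprime.

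(c) Multiplication by $(u,v)$ is an isomorphism $E_{2a-1}\to E_{2a}^{\oplus2}$. So $\partial$ is a sum of two copies of a map $\Hom(V_{a+1},V_{2a-1})\to\Hom(V_a,V_{2a})$, with kernel $V_{a-2}$ as in (b). This kernel has dimension $a-1=2a(a+2)-(a+1)(2a+1)$, so the map is onto.

(d) For $i<2a-1$ the products vanish, and hence so does the element. For $i=2a-1$ write it as $g_1u^{a-1}v^a+g_2u^av^{a-1}$. Both $sg_j$ and $tg_j$ involve only even powers of $s$, which forces $g_j=0$.
\end{proof}

\subsection*{Three factors}
Let $T=\Lambda\otimes\Lambda\otimes\Lambda$, graded by $\mathbb N^3$. For $\nu=1,2,3$, let $\nn_\nu$ be the ideal generated by the four variables of the $\nu$-th factor, and let $U_\nu$ be the copy of $U$ in that factor. Given a configuration, take $a$ so large that we can place it in $U_2^\ev$, and can choose the bases in \eqref{eq:R} with
\[
R_{12}\subset U_1^\ev\otimes U_2^\ev,\qquad R_{23}\subset U_2^\ev\otimes U_3^\ev .
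\]
Let $I\subset T$ be generated by the three copies of the $f_{w,m}$, together with elements $r$ forming bases of $R_{12}$ and $R_{23}$. We write $g$ for any one of these generators. Our algebra is
\[
A=T/I=G^{\otimes3}/(R_{12}\otimes G+G\otimes R_{23}).
\]
Singling out the $\nu$-th factor, and putting $B=A/\nn_\nu A$, we have
\begin{equation}\label{eq:split}
A=(G\otimes B)/L\qquad\text{with }L\subset U^\ev\otimes B .
\end{equation}
By Lemma~\ref{lem:G}(d), the annihilator of $\nn_\nu$ in $A$ is therefore $\nn_\nu^{2a}A$.

The syzygies of the generators $g$ over $T$ are generated by four kinds:
\begin{itemize}
\item Koszul syzygies;
\item \emph{high} syzygies, which are homogeneous of degree greater than $2a$ in some factor;
\item the three copies of the linear syzygies \eqref{eq:lin};
\item \emph{top} syzygies, that is, the elements of the kernel of
\[
(R_{12}\otimes U_3)\oplus(U_1\otimes R_{23})\longrightarrow U_1\otimes U_2\otimes U_3 .
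\]
\end{itemize}
Indeed, the first three kinds account for the ideal of $G^{\otimes3}$, by Lemma~\ref{lem:G}(a) and the K\"unneth formula. In $G^{\otimes3}$, the submodule $R_{12}\otimes G$ is presented by the relations $\nn_1r=\nn_2r=0$, which are high. The same holds for $G\otimes R_{23}$, with $\nn_2$ and $\nn_3$. These two submodules meet only in degree $(2a,2a,2a)$.

\subsection*{Standard systems}
A \emph{standard system} over $C$ is a lift $\tilde g\in T_C$ of each generator $g$, presented in the following form. For the first factor,
\begin{equation}\label{eq:std}
\begin{gathered}
\tilde f_{w,m}=F_w\,m+\phi_{w,m},\\
F_w\in\Big(\bigoplus_{i>a}V_{i-a-1}\otimes D_i\otimes\Lambda\otimes\Lambda\Big)_C,\qquad
\phi_{w,m}\in(\Lambda_{\ge2a-1}\otimes\Lambda\otimes\Lambda)_C,
\end{gathered}
\end{equation}
where $F_w\equiv w^{a+1}$ and $\phi_{w,m}\equiv0$ modulo $\mm$. The other two factors are treated in the same way. For $r\in R_{12}$ we require $\tilde r\in(U_1\otimes U_2\otimes\Lambda)_C$, and for $r\in R_{23}$ we require $\tilde r\in(\Lambda\otimes U_2\otimes U_3)_C$. The \emph{leading part} of $\tilde r$ is its component of the same degree as $r$. In $F_wm$, $\phi_{w,m}$ and $\tilde r$ we allow only terms of degree at most $2a$ in each factor, so a system has finitely many coefficients.

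Let $\tilde I$ be the ideal generated by the system, and $\tilde A=T_C/\tilde I$. Choose a set $\cB$ of monomials of $T$ forming a basis of $A$. For $d\in\mathbb N^3$, the subscript $\ge d$ will select the monomials whose degree is at least $d$ in each component. Each $\tilde g$ lies in $T_{C,\ge\deg g}$. It follows that
\begin{equation}\label{eq:div}
T_{C,\ge d}\subset\tilde I+C\,\cB_{\ge d}.
\end{equation}
To see this, write a monomial of $T_{\ge d}$ as a homogeneous combination of $\cB$ and the $g$. Replacing $g$ by $\tilde g$ leaves an error in $\mm T_{C,\ge d}$, and we iterate until the power of $\mm$ vanishes. In particular $T_{C,\ge d}\subset\tilde I$ if some component of $d$ exceeds $2a$.

Thus $\cB$ generates $\tilde A$, and $\tilde A$ is flat exactly when $\cB$ is a basis. This is a closed condition on the coefficients. So the functor $\cF$ of flat standard systems is pro-represented by a complete Noetherian local ring.

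Say that a syzygy $\sum\sigma_gg=0$ \emph{lifts} if $\sum\tilde\sigma_g\tilde g\in\mm\tilde I$ for lifts $\tilde\sigma_g$ of its coefficients. The choice of these lifts does not matter. By the usual criterion \cite[\S3]{ArtinL}, $\tilde A$ is flat if and only if a generating set of syzygies lifts. Koszul syzygies always lift. So does a high syzygy of degree $d$, because with homogeneous $\tilde\sigma_g$ the sum lies in $\mm T_{C,\ge d}\subset\mm\tilde I$.

\begin{lemma}\label{lem:top}
Suppose that the linear syzygies lift. Then the system is flat if and only if the leading parts of the $\tilde r$ span an element of $\cR(C)$.
\end{lemma}

\begin{proof}
Let $\tilde K\subset(U_1\otimes U_2\otimes U_3)_C$ be formed from the leading parts, and let $Q$ be the quotient. Replacing the leading parts by the full $\tilde r$ changes an element of $\tilde K$ by terms which have coefficients in $\mm$ and degree greater than $2a$ in some factor. Such terms lie in $\mm\tilde I$.

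If $Q$ is free, each top syzygy extends to an exact relation among the leading parts, and therefore lifts. So the system is flat. Conversely, we have $\tilde K\subset\tilde I$, so $Q$ maps to $\tilde A$. By Nakayama's lemma, $Q$ is generated by the members of $\cB$ of degree $(2a,2a,2a)$. If $\tilde A$ is flat, their images are independent, so $Q$ is free.
\end{proof}

\begin{lemma}\label{lem:lift}
Take a flat standard system over $C$, and any lifts of its leading parts to $C'$. Then the system extends to a standard system over $C'$, with these leading parts, for which the linear syzygies lift.
\end{lemma}

\begin{proof}
Choose any standard extension with the given leading parts, and let $I'$ be its ideal. Evaluate a linear syzygy $\sigma$ of the $\nu$-th factor on it. The terms $F_wm$ cancel, so the value $e_\sigma$ lies in $\mm'\nn_\nu^{2a}T_{C'}$. By \eqref{eq:div}, modulo $\mm'I'$ it is a combination of members of $\cB$ of degree $2a$ in the $\nu$-th factor. The coefficients vanish over $C$, where the system is flat. Hence
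\[
e_\sigma\equiv\epsilon\,\bar e_\sigma\pmod{\mm'I'},\qquad\bar e_\sigma\in\nn_\nu^{2a}A .
\]
Apply Lemma~\ref{lem:G}(c), tensored with the other two factors, for $w=u$ and for $w=v$. It provides elements $\chi_{w,m}$, of degree $2a-1$ in the $\nu$-th factor, on which every such $\sigma$ takes the value $-\bar e_\sigma$ in $A$.

Add $\epsilon\chi_{w,m}$ to $\phi_{w,m}$. This does not change $\mm'I'$, which contains $\epsilon I$. So all the $e_\sigma$ now lie in $\mm'I'$. The values of the linear syzygies of the other factors are unchanged, and we may treat the three factors in turn.
\end{proof}

\begin{proposition}\label{prop:smooth}
The natural morphisms $\cF\to\cR$ and $\cF\to\DA$ are smooth.
\end{proposition}

\begin{proof}
The first morphism is defined by Lemma~\ref{lem:top}, and is smooth by Lemmas~\ref{lem:top} and~\ref{lem:lift}.

For the second, let $A'$ be a flat deformation over $C'$ whose reduction is identified with $T_C/\tilde I$, for a flat standard system over $C$. By Lemma~\ref{lem:lift}, extend this to a standard system $(g')$ over $C'$ for which the Koszul, high and linear syzygies lift.

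Write $T=S/(\omega_1,\omega_2,\omega_3)$, where $S$ is the polynomial ring in twelve variables. Lift the presentation of $T_C/\tilde I$ to a surjection $\pi:S_{C'}\to A'$. If $h\in S_{C'}$ maps to zero in $T_C/\tilde I$, then $\pi(h)=\epsilon\psi(h)$ for a unique $\psi(h)\in A$. We adjust $\pi$ and the $g'$ until these errors vanish.

\step{The quadrics:}
Fix $\nu$, and work in the variables of that factor. The identity
\[
y_1\cdot x_1^ax_2-y_2\cdot x_1^{a+1}+x_1^a\omega_\nu=0
\]
in $S$ represents one of the linear syzygies. Let $h_1,h_2\in S_{C'}$ represent the two corresponding members of the system, and reduce to $x_1^ax_2$ and $x_1^{a+1}$. Since the syzygy lifts and $T_{C'}$ is flat, the element $y_1h_1-y_2h_2+x_1^a\omega_\nu$ lies in $\mm'$ times the ideal generated by the system and the three quadrics. So $\pi$ kills it, and
\[
x_1^a\,\psi(\omega_\nu)\in(y_1,y_2)A .
\]
By \eqref{eq:split}, $A/(y_1,y_2)A=k[x_1,x_2]/(x_1,x_2)^{a+1}\otimes B$. Therefore $\psi(\omega_\nu)\in\nn_\nu A$.

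Up to sign, the partial derivatives of $\omega_\nu$ are the four variables generating $\nn_\nu$. Changing their images under $\pi$ by multiples of $\epsilon$, we can thus achieve $\psi(\omega_\nu)=0$, without affecting the other two quadrics. Do this for each $\nu$. Then $\pi$ is defined on $T_{C'}$. Write $\psi(g)$ for $\psi(g')$. Every syzygy which lifts gives a relation $\sum\sigma_g\psi(g)=0$ in $A$.

\step{The generators $f_{w,m}$:}
Decompose $\psi(f_{w,m})$ according to its degree $i$ in the factor to which $f_{w,m}$ belongs. For $i\le2a-2$, the relations \eqref{eq:lin} hold in $G_{i+1}\otimes B$, by \eqref{eq:split}. By Lemma~\ref{lem:G}(b), this component is $m$ times an element of $V_{i-a-1}\otimes E_i\otimes B$ which is independent of $m$. So these components are represented by changes of $F_w$ allowed in \eqref{eq:std}. The components with $i\ge2a-1$ are represented by allowed changes of $\phi_{w,m}$. In particular $\psi(f_{w,m})\in\nn_\nu^{a+1}A$ for the generators of the $\nu$-th factor.

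\step{The generators $r$:}
Let $r\in R_{12}$, and let $z$ be a variable of the factor $\nu=1$ or $2$. Since $G_{2a+1}=0$, we have $zr=\sum q_{w,m}f_{w,m}$, with the $f_{w,m}$ from that factor and $q_{w,m}\in\nn_\nu^a$. This is a high syzygy, so
\[
z\,\psi(r)=\sum q_{w,m}\psi(f_{w,m})\in\nn_\nu^{2a+1}A=0 .
\]
Thus $\psi(r)$ is killed by $\nn_1$ and $\nn_2$. Since $A$ is trigraded and the annihilator of $\nn_\nu$ is $\nn_\nu^{2a}A$, the element $\psi(r)$ is represented in $U_1\otimes U_2\otimes\Lambda$. The case $r\in R_{23}$ is the same.

\medskip
With these representatives, the elements $g'-\epsilon\psi(g)$ form a standard system which extends the given one and lies in $\ker\pi$. They reduce to generators of $I$, and $A'$ is flat, so they generate $\ker\pi$. This system is therefore flat, and it presents $A'$.
\end{proof}

\section{Singularities of the deformation space}

\begin{thm}\label{thm:manifold}
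The space $\Def_c(T^n)$ is a topological manifold if and only if $n\le2$. For $n\ge3$, no neighborhood of the Euclidean structure is a topological manifold.
\end{thm}

\begin{proof}
For $n=1$ the space is a point, and for $n=2$ it is a plane \cite{BG}. For $n\ge3$ we exhibit two open $\GL(n,\R)$-orbits in $\cN_n(\R)$ of different dimensions.

The first consists of the algebras $N$ containing an element $v$ with $v^n\ne0$. This is an open condition, and it forces $N\cong t\R[t]/(t^{n+1})$. The automorphism group has dimension $n$, so the orbit has dimension $n(n-1)$.

The second consists of the algebras containing no two-dimensional subspace $W$ with $W^2=0$. This is open because the Grassmannian is compact. If $N^j\ne0=N^{j+1}$ with $j\ge3$, then $N^{j-1}$ contains such a $W$. So here $N^3=0$, and then $N^2$ must be a line. The product is a quadratic form on $N/N^2$ with values in $N^2$. An isotropic vector would span a forbidden $W$ together with $N^2$, so the form is definite. Conversely, every definite form gives an algebra of the required kind. These algebras form one orbit, of dimension $(n-1)+n(n-1)/2$.

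The two dimensions differ by $(n-1)(n-2)/2>0$. Both orbits are invariant under scaling, so both accumulate at $\mu=0$, the Euclidean structure. The theorem follows from invariance of domain.
\end{proof}

\begin{thm}\label{thm:main}
Let $\cX$ be an affine scheme of finite type over $\Z$, and let $\px\in\cX(\R)$. For infinitely many $n$ there are a point $\mu\in\Def_c(T^n)=\cN_n(\R)$, an integer $l$, and an isomorphism of real analytic germs
\[
(\Def_c(T^n),\mu)\;\cong\;(\cX(\R),\px)\times(\R^l,0).
\]
The isomorphism respects the possibly nonreduced structures given by the equations of $\cN_n$ and $\cX$. The affine torus $\mu$ has a twelve-dimensional space of parallel $1$-forms.
\end{thm}

\begin{proof}
Take $k=\R$. Apply Lemma~\ref{lem:mnev}, and form the algebra $A$ of \S4 for any sufficiently large $a$. By Lemmas~\ref{lem:mnev} and~\ref{lem:tensor} and Proposition~\ref{prop:smooth}, the functors
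\begin{equation}\label{eq:chain}
\widehat\cX,\qquad\cI,\qquad\cR,\qquad\cF,\qquad\DA
\end{equation}
are all equivalent. Let $N$ be the maximal ideal of $A$, and let $n=\dim N$, which tends to infinity with $a$. A basis of $N$ gives a point $\mu\in\cN_n(\R)$. All the defining relations of $A$ have degree at least two, so $\dim N/N^2=12$.

\step{Adjoining a unit is a smooth morphism $\widehat\cN_n\to\DA$:}
By Proposition~\ref{prop:smooth} and induction on the length of $C$, every deformation $\tilde A$ of $A$ is presented by a standard system. The twelve variables then generate an ideal $\tilde N$ with $\tilde A=C\oplus\tilde N$. By \eqref{eq:div}, elements of $\tilde N$ act by strictly triangular matrices in the basis $\cB$, ordered by total degree. As the trace of $1$ is the unit $n+1$, the ideal $\tilde N$ is the kernel of the trace.

So in every deformation of $A$ the kernel of the trace is an ideal, free of rank $n$. A lift of the deformation to $\widehat\cN_n$ is the same as a basis of this ideal lifting the basis of $N$. Bases extend along small extensions, which proves smoothness.

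\step{Removing the extra variables:}
Let $O_1$ and $O_2$ be the complete local rings of $\cX_\R$ at $\px$ and of $(\cN_n)_\R$ at $\mu$. We now have an isomorphism
\[
O:=O_1[[u_1,\dots,u_p]]\cong O_2[[v_1,\dots,v_q]].
\]
An automorphism of $N$ is determined by the images of twelve generators, so the orbit of $\mu$ has dimension at least $n^2-12n$. For large $a$, the embedding dimension of $O_2$ therefore exceeds that of $O_1$, and $p\ge q$.

Choose $q$ elements of the maximal ideal of $O$ with generic linear parts. They form a system of power series variables over $O_2$, and part of such a system over $O_1$. Dividing by them gives $O_2\cong O_1[[u_1,\dots,u_{p-q}]]$. Finally, analytic local algebras with isomorphic completions are isomorphic \cite{Artin68}.
\end{proof}

\subsection*{The Hilbert scheme of points}

\begin{thm}\label{thm:hilb}
Murphy's law holds for the Hilbert scheme of points $\Hilb(\A^{12}_\Z)$. That is, for every point $\px$ of a scheme $\cX$ of finite type over $\Z$, there is a scheme $\mathcal Z$ with smooth morphisms to $\cX$ and to $\Hilb(\A^{12}_\Z)$, such that $\px$ lies in the image of the first.
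\end{thm}

\begin{proof}
We may assume that $\cX$ is affine. Smooth morphisms are open, so we may also specialize $\px$ to a closed point. Let $k$ be a sufficiently large finite extension of its residue field, and construct $A$ as before. The functors \eqref{eq:chain} are again equivalent.

The twelve generators of $A$ define a $k$-point of $\Hilb(\A^{12}_\Z)$. The functor of its lifts is smooth over $\DA$, because generators can be lifted. So it is equivalent to $\widehat\cX$.

Base change both schemes to an \'etale $\Z$-algebra having a point with residue field $k$, and multiply them by suitable affine spaces. The complete local rings at the two points then become isomorphic. By Artin approximation \cite[Corollary 2.6]{Artin69}, the two points have a common \'etale neighborhood, which we take for $\mathcal Z$.
\end{proof}

\subsection*{Remarks}
The singularities in Theorem~\ref{thm:main} are visible in the topology alone, so no other choice of coordinates removes them. For example, the real algebraic set $\{z_1z_2=z_3^m\}\subset\mathbb C^3=\R^6$ is a cone on a lens space with fundamental group $\Z/m$. Hence every finite cyclic group occurs as torsion in a local homology group of some $\Def_c(T^n)$.

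We do not claim that twelve is the least possible number in Theorems~\ref{thm:main} and~\ref{thm:hilb}. For his theorem, Jelisiejew \cite{Jel} suggests six or even four. We also leave open whether each singularity appears on $\Def_c(T^n)$ for all sufficiently large $n$.

\end{document}
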